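\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{times}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\de}{{\rm d}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}_s}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\bc}{{\bf c}}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\bX}{{\bf X}}
\newcommand{\ex}{{\bf e}}
\newcommand{\M}{{\bf M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\D}{\mathsf{D}}
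\newcommand{\rH}{{\rm H}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\dv}{{\rm div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Sharp rates and stationary nonlocal partitions]{Sharp rates for fractional multi-phase transitions\\ and regularity of stationary nonlocal partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

When the interactions in a phase-field model decay slowly enough, the sharp interface limit is itself nonlocal. The model case is the fractional Allen-Cahn system
\begin{equation}\label{AC}
(-\Delta)^su+\eps^{-2s}\nabla W(u)=0\quad\text{in }\Omega\,,\qquad s\in(0,1/2)\,,
\end{equation}
where $u:\R^n\to\R^d$, $n\geq2$, and $\Omega$ is a smooth bounded open set. Its solutions are the critical points of $\cE(u,\Omega)+\eps^{-2s}\int_\Omega W(u)$, with
$$\cE(u,\Omega):=\frac{\gamma_{n,s}}4\iint_{\R^{2n}\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(y)|^2}{|x-y|^{n+2s}}\,\de x\de y\,.$$
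For a scalar double-well potential, minimizers converge as $\eps\to0$ to the nonlocal minimal surfaces of \cite{CRS}, see \cite{SV}, and general critical points were treated in \cite{MSW}. Gabard and Millot \cite{GM} extended this analysis to systems. We keep their assumptions on the potential:
\begin{enumerate}
\item[(H1)] $W\in C^2(\R^d;[0,\infty))$;
\item[(H2)] $\cZ:=\{W=0\}=\{\ba_1,\ldots,\ba_m\}$ with $m\geq2$, and $D^2W>0$ on $\cZ$;
\item[(H3)] $c_1(t^{p-1}-c_2)\leq\partial_\nu W(t\nu)\leq c_3(t^{p-1}+1)$ for $|\nu|=1$ and $t>0$, with $p>1$ and $c_i>0$.
\end{enumerate}

A map $u=\sum_j\chi_{E_j}\ba_j$ with $\cE(u,\Omega)<\infty$ is called {\sl stationary} in $\Omega$ if the first variation $\delta\cE(u)[X]$ along the flow of $X$ vanishes for all $X\in C^1_c(\Omega;\R^n)$. Equivalently, $(E_1,\ldots,E_m)$ is a nonlocal minimal partition for the coefficients $\sigma_{ij}=|\ba_i-\ba_j|^2$. Such a map is locally constant in $\Omega$ outside the relatively closed null set $\Sigma(u):=\Omega\cap\bigcup_j\partial E_j$.

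Let $\eps_k\to0$, and let $u_k$ solve \eqref{AC} with uniformly bounded energy. Assume that the exterior data are locally Lipschitz, uniformly bounded, and converge a.e. to a $\cZ$-valued map. The main theorem of \cite{GM} states that a subsequence converges to a stationary map $u_*$. The convergence holds in $H^{s'}_{\rm loc}(\Omega)$ for $s'<\min(2s,1/2)$, and $W(u_k)=O(\eps_k^{\min(4s,\beta)})$ in $L^1_{\rm loc}(\Omega)$ for each $\beta<1$. The rate $\eps_k^{\min(4s,1)}$ and the rectifiability of $\Sigma(u_*)$ are conjectured there. Our first result gives the exact rate, which is
$$\omega_s(\eps):=\eps^{4s}\ \text{ if }s<\tfrac14\,,\qquad\omega_s(\eps):=\eps|\log\eps|\ \text{ if }s=\tfrac14\,,\qquad\omega_s(\eps):=\eps\ \text{ if }s>\tfrac14\,.$$

\begin{theorem}\label{thmAC}
Let $u_k\to u_*$ be as above, and let $\Omega'\Subset\Omega$ be open. Then, for $k$ large,
\begin{itemize}[leftmargin=25pt]
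\item[\rm(i)] $\int_{\Omega'}|\nabla u_k|\leq C$, and $u_k\to u_*$ strongly in $H^{s'}_{\rm loc}(\Omega)$ for every $s'<1/2$;
\item[\rm(ii)] $|\mathscr T_r(\{\dist(u_k,\cZ)\geq t\}\cap\Omega')|\leq C_t\,r$ for $t>0$ and $\eps_k\leq r\leq1$;
\item[\rm(iii)] $\int_{\Omega'}W(u_k)\leq C\omega_s(\eps_k)$, and $\int_{\Omega'}W(u_k)\geq C^{-1}\omega_s(\eps_k)$ if $\Sigma(u_*)$ meets $\Omega'$.
\end{itemize}
Moreover, Theorem \ref{thmall} applies to $u_*$, and so does Theorem \ref{thmreg} for non-resonant wells.
\end{theorem}

The conjectured rate is thus correct exactly when $s\neq1/4$. The range in (i) is optimal, since a map with a jump is not in $H^{1/2}$. For scalar double-well potentials, (ii), the upper bound in (iii) and rectifiability are due to Wang, Wei and Wu \cite{WWW}, who improved \cite{CCS,MSW} and observed that layer solutions attain the rate. Our proof of these items follows theirs in using the method of Naber and Valtorta \cite{NV}.

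\vskip3pt
Most of this article concerns the regularity of the limit. A point of $\Sigma(u)$ is {\sl regular} if, near it, $u$ takes two values separated by a $C^\infty$ hypersurface. The other points form a relatively closed set ${\rm Sing}(u)$. A point is {\sl flat} if some blow-up of $u$ there takes two values separated by a hyperplane.

Partial regularity of partitions with $m\geq3$ has been known only for {\sl minimizers}: for equal coefficients \cite{CM}, for nearly equal coefficients \cite[Theorem 1.4]{GM}, for three phases with the strict triangle inequality \cite{CN}, \cite[Theorem 1.5]{GM}, and for three phases with a strictly reversed inequality and $s$ close to $1/2$ \cite[Theorem 1.6]{GM}. These proofs remove the minority phases by comparison with a competitor, which is not possible for a critical point. For {\sl two} phases, K. Wang and Y. Wang \cite{WW} recently proved that flat points of stationary sets are regular. They use that no boundary point has smaller density than a half-space. With several phases, an interface could split into thin layers or chains of small bubbles, all of lower density. For arbitrary wells we prove the following.

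\begin{theorem}\label{thmall}
Let $s\in(0,1/2)$, let $\cZ\subset\R^d$ be any finite set, and let $u$ be stationary in $\Omega$. Then
\begin{itemize}[leftmargin=25pt]
\item[\rm(i)] $\Sigma(u)$ is $(n-1)$-rectifiable with locally finite upper Minkowski content, and each $E_j$ has locally finite perimeter in $\Omega$;
\item[\rm(ii)] the regular points form an open and dense subset of $\Sigma(u)$.
\end{itemize}
\end{theorem}

The only obstruction to the regularity of flat points turns out to be one-dimensional.

\begin{definition}
Given $s$, the set $\cZ$ is {\sl resonant} if there is a step function $U:\R\to\cZ$ with finitely many jumps, and at least two, such that $U(x_n)$ is stationary in every ball of $\R^n$.
\end{definition}

\begin{theorem}\label{thmreg}
Let $s\in(0,1/2)$, let $\cZ$ be non-resonant, and let $u$ be stationary in $\Omega$. Then every flat point of $u$ is regular. Consequently, ${\rm Sing}(u)$ has Hausdorff dimension at most $n-2$, and it is countable if $n=2$.
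\end{theorem}

\begin{proposition}\label{propres}
For every $s\in(0,1/2)$, the set $\cZ$ is non-resonant in each of the following cases:
\begin{itemize}[leftmargin=25pt]
\item[\rm(a)] $m$ is arbitrary and $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for all distinct $i,j,k$;
\item[\rm(b)] $m=3$ and the wells do not form a right triangle;
\item[\rm(c)] $m$ is arbitrary, $d\geq2$, and $(\ba_1,\ldots,\ba_m)$ lies outside a Lebesgue null subset of $(\R^d)^m$.
\end{itemize}
\end{proposition}

Cases (a) and (b) contain all the coefficients allowed in \cite[Theorems 1.4--1.6]{GM}, now without minimality and for all $s$. For $m\geq4$, Theorem \ref{thmreg} is new even for minimizers. The bound $n-2$ is attained by triple junctions \cite{CN}.

The first assertion of Theorem \ref{thmreg} is false for some resonant wells. Take $\cZ=\{0,1\}^2$ and $u=(\chi_E,\chi_F)$. Let $E\subset\R^3$ be the circular nonlocal minimal cone of \cite{DPW}, and let $F$ be its tangent half-space at a point $x_0\neq0$ of $\partial E$. The energy splits into a sum, so $u$ is stationary near $x_0$. The point $x_0$ is flat and not regular. We do not know whether the dimension bound holds for resonant wells. For $\cZ=\{0,1\}^2$ it would already imply a unique continuation property for pairs of smooth nonlocal minimal surfaces. We also do not prove that ${\rm Sing}(u)$ is locally finite for $n=2$, as is stated for minimizers in \cite{GM}.

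\vskip3pt
To prove Theorem \ref{thmreg}, we approximate $\Sigma(u)$ near a flat point by a Lipschitz graph. The discs where the approximation fails define a measure $\m$ on $\R^{n-1}$. An excess decay argument in the tradition of \cite{All,Sim}, which plays the role of \cite[Theorem 1.4]{WW}, gives $\m(D'_r)\leq Cr^{n-2s+s}$ at the flat point. The main new step is an estimate in the opposite direction. After subtracting a smooth solution, in the spirit of the center manifold \cite{Alm}, we show that the small-scale structure produces a defect measure (compare \cite{Lin}) whose tangential stress is definite and divergence free. Like the adjoint solutions in \cite{Bau,FS}, such a measure cannot vanish too fast: its order is at most $n-2s$. The two estimates force $\m=0$.

Section \ref{secprel} collects known facts, and Theorem \ref{thmAC} is proved in Section \ref{secvol}. Resonance is discussed in Section \ref{secres}. Sections \ref{secflat} and \ref{secdecay} lead to the excess decay, and Section \ref{secharn} contains the lower bound on $\m$. The regularity theorems are proved in Section \ref{secproof}.

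\subsection*{Notation}
We set $\alpha:=2s$, $a:=1-\alpha$ and $K(x):=|x|^{-n-\alpha}$. Points of $\R^{n+1}_+$ are $\bx=(x,z)=(x',\by)$, with $\by=(x_n,z)$ and $\rho:=|\by|$. The gradient in $x'$ is $\nabla'$. We write $B_r^+$, $D_r$ and $D'_r$ for half balls of $\R^{n+1}_+$, balls of $\R^n$ and balls of $\R^{n-1}$. The $r$-neighborhood of $A$ is $\mathscr T_r(A)$, and $u_{x,r}:=u(x+r\,\cdot)$.

\section{Preliminaries}\label{secprel}

\subsection{Extension and first variation}
For bounded $u$, let $v=u^\e$ be the Caffarelli-Silvestre extension, obtained by convolution with $c\,z^\alpha|\bx|^{-n-\alpha}$. It solves $\dv(z^a\nabla v)=0$, so it is real analytic in $\R^{n+1}_+$. Its conormal derivative is a multiple of $(-\Delta)^su$, and $\widehat v(\xi,z)=\widehat u(\xi)k(z|\xi|)$ with $k$ bounded and exponentially decaying. We set ${\bf E}_s(v,G):=\frac{\boldsymbol\delta_s}2\int_Gz^a|\nabla v|^2$, with the constant $\boldsymbol\delta_s$ of \cite{GM}.

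Let $u$ have finite energy near the support of $X\in C^1_c$. A change of variables gives
\begin{equation}\label{varker}
\delta\cE(u)[X]=\frac{\gamma_{n,s}}4\iint|u(x)-u(y)|^2k_X(x,y)\,\de x\de y\,,
\end{equation}
where
$$k_X(x,y):=\Big(\dv X(x)+\dv X(y)-(n+\alpha)\frac{(x-y)\cdot(X(x)-X(y))}{|x-y|^2}\Big)K(x-y)\,.$$
If $\bX$ is a compactly supported $C^1$ extension of $(X,0)$, then $\delta\cE(u)[X]=\frac{\boldsymbol\delta_s}2I(v,\bX)$ by \cite[Corollary 2.14]{MSW}, where
\begin{equation}\label{varext}
I(v,\bX):=\int z^a\Big\{|\nabla v|^2\Big(\dv\bX+\frac az\bX_{n+1}\Big)-2\sum_{i,j}\partial_iv\cdot\partial_jv\,\partial_j\bX_i\Big\}\,.
\end{equation}
Finally, if $u_2$ is bounded and constant near ${\rm spt}\,X$, expanding the quadratic energy yields
\begin{equation}\label{forcing}
\delta\cE(u_1+u_2)[X]=\delta\cE(u_1)[X]+\int u_1\cdot\dv(g\otimes X)\,,\qquad g:=(-\Delta)^su_2\,.
\end{equation}

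\subsection{Monotonicity and compactness}
By an {\sl $\eps$-solution} we mean a bounded solution of \eqref{AC} if $\eps>0$, and a stationary map if $\eps=0$. We write
$$\Theta(x,r):=r^{\alpha-n}\Big({\bf E}_s(v,B^+_r(x))+\eps^{-\alpha}\int_{D_r(x)}W(u)\Big)\,,$$
omitting the last term when $\eps=0$. In that case $\Theta(x):=\lim_{r\to0}\Theta(x,r)$. We use the following facts.
\begin{enumerate}[leftmargin=28pt]
\item[(F1)] (\cite[Lemma 4.2]{MSW}, \cite[Corollaries 3.3, 3.4, Lemma 5.3]{GM}.) For $t<r$,
$$\Theta(x_0,r)-\Theta(x_0,t)\geq\boldsymbol\delta_s\int_{B_r^+(x_0)\setminus B^+_t(x_0)}z^a\frac{|(\bx-x_0)\cdot\nabla v|^2}{|\bx-x_0|^{n+2-\alpha}}\,,$$
with equality if $\eps=0$.
\item[(F2)] (\cite[Theorems 4.5, 5.7, Lemma 5.9, Corollary 5.10]{GM}.) Let $u_k$ be uniformly bounded $\eps_k$-solutions in $D_R$, with $\eps_k\to0$ and $\Theta(0,R)$ bounded. Along a subsequence, $v_k\to v_*$ strongly in $H^1_{\rm loc}(B_R^+\cup D_R,z^a\de\bx)$, and the potential term tends to $0$ locally. The limit is stationary, with $\cZ$-valued trace $u_*$ on $D_R$, and $u_k\to u_*$ locally uniformly in $D_R\setminus\Sigma(u_*)$. If $\eps_k=0$, then $\Sigma(u_k)\to\Sigma(u_*)$ locally in the Hausdorff sense, and the density is upper semicontinuous along the sequence.
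\item[(F3)] (\cite[Proposition 5.23, Theorem 5.24]{GM}.) For stationary $u$, the non-flat points of $\Sigma(u)$ form a set of Hausdorff dimension at most $n-2$, countable if $n=2$.
\end{enumerate}
At a flat point between $\ba_i$ and $\ba_j$, the density is $\sigma_{ij}$ times a constant depending on $n$ and $s$. Arguing by contradiction with (F2), we also have, for stationary $u$ and $x\in\Sigma(u)$ with $\Theta(x,2r)\leq\Lambda$,
\begin{equation}\label{dens}
|\{u\neq\ba\}\cap D_r(x)|\geq c(\Lambda)\,r^n\qquad\forall\ba\in\cZ\,.
\end{equation}

\section{Volume of transition sets and sharp rates}\label{secvol}

In this section we prove Theorem \ref{thmAC} and Theorem \ref{thmall}(i). Fix $\varrho>0$ so small that the closed balls of radius $\varrho$ around the wells are disjoint and $D^2W\geq c\,I$ on them. Set $S:=\{\dist(u,\cZ)\geq\varrho\}$ if $\eps>0$, and $S:=\Sigma(u)$ if $\eps=0$. In (F2), limits of points of the sets $S$ belong to $\Sigma(u_*)$.

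\subsection{The volume estimate}

\begin{proposition}\label{propvol}
Let $u$ be an $\eps$-solution in $D_{100}$ with $|u|\leq b$ and $\Theta(0,100)\leq\Lambda$. Then $|\mathscr T_r(S\cap D_1)|\leq Cr$ for $\eps\leq r\leq1$, where $C=C(n,s,W,\varrho,b,\Lambda)$.
\end{proposition}

We use the discrete Reifenberg theorem of \cite{NV}, in the form stated in \cite[Section 4]{WWW}. Let $D_{t_i}(y_i)$ be disjoint, with $y_i\in D_1$ and $t_i\leq1$. Set $\mu:=\sum t_i^{n-1}\delta_{y_i}$ and $\beta(y,\tau)^2:=\inf_L\tau^{-n-1}\int_{D_\tau(y)}\dist(\cdot,L)^2\de\mu$, where $L$ ranges over affine hyperplanes. If
\begin{equation}\label{reif}
\int_0^{2r}\!\!\int_{D_r(x)}\beta(y,\tau)^2\,\de\mu(y)\frac{\de\tau}\tau\leq\delta_nr^{n-1}\qquad\forall x\in D_1\,,\ r\leq1\,,
\end{equation}
then $\mu(D_1)\leq C_n$. The covering argument below is a variant of those in \cite{NV,EE,WWW}.

\begin{proof}
{\it Step 1: Approximating planes.} Let $x\in S\cap D_1$ and ${\bf k}\eps\leq\tau\leq2$, and set $A:=D_\tau(x)\times(4\tau,5\tau)$. If ${\bf k}$ is large, then $\int_Az^a|\nabla_xv|^2\geq c\tau^{n-\alpha}$. Otherwise (F2) and analyticity would give a limit independent of $x$ with $0\in\Sigma$.

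Hence the nonnegative quadratic polynomial $q(y):=\tau^{\alpha-n}\int_Az^a|(\bx-y)\cdot\nabla v|^2$ has a Hessian with an eigenvalue at least $c$. So $\dist(y,L)^2\leq Cq(y)$ for some hyperplane $L$. By (F1),
\begin{equation}\label{plane}
\dist(y,L)^2\leq C\tau^2p(y,\tau)\quad\forall y\in D_\tau(x)\,,\qquad p(y,\tau):=\Theta(y,8\tau)-\Theta(y,4\tau)\,.
\end{equation}

\noindent{\it Step 2: Packing.} We claim that there is $\delta_1>0$ with the following property. If finitely many disjoint discs $D_{t_i}(y_i)$ satisfy $y_i\in S\cap D_1$, $2{\bf k}\eps\leq t_i\leq1$ and $\Theta(y_i,16)-\Theta(y_i,t_i)\leq\delta_1$, then $\sum t_i^{n-1}\leq C_n$.

Let $\mu_t:=\sum_{t_i\leq t}t_i^{n-1}\delta_{y_i}$. We show by induction on dyadic $t\leq1$ that $\mu_t(D_t(x))\leq C_nt^{n-1}$ for all $x$. This is trivial for small $t$. If it holds up to $t/2$, then disjointness and a covering give $\mu_{4\tau}(D_{3\tau}(x))\leq C\tau^{n-1}$ for all $x$ and $\tau\leq2t$.

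Let $\mu$ be the restriction of $\mu_t$ to a disc of radius $t$, and let $y\in{\rm spt}\,\mu$. Then $\beta(y,\tau)=0$ unless $D_\tau(y)$ contains two centers. In that case all its centers have $t_i\leq2\tau$, and \eqref{plane} gives
$$\beta(y,\tau)^2\leq C\tau^{1-n}\int_{D_\tau(y)}p(\cdot,\tau)\,\de\mu_{2\tau}\,.$$
Since $\int_{t_i/2}^2p(y_i,\tau)\de\tau/\tau\leq\delta_1$, Fubini's theorem bounds the left side of \eqref{reif} by $C\delta_1\mu_{4r}(D_{3r}(x))\leq C\delta_1r^{n-1}$ for $r\leq t$. For $\delta_1$ small, the Reifenberg theorem at scale $t$ closes the induction.

\vskip3pt
\noindent{\it Step 3: Induction on the density.} Fix $r_0\in(0,1]$ with $r_0\geq2{\bf k}\eps$. Let $P(\lambda)<\infty$ be the supremum of $(r_0/r)^{n-1}\#F$ over all $r\in[r_0,1]$ and all $r_0$-separated sets $F\subset S\cap D_1$ that lie in a disc of radius $r$ and satisfy $\Theta(\cdot,16r)\leq\lambda$ on $F$.

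Consider such a set $F$, and let $\kappa,\delta>0$ be small. For $y\in F$ and $t\leq r$, call $D_t(y)$ {\sl thin} if
$$\{y'\in F\cap D_{5t}(y):\Theta(y',16\kappa t)>\lambda-\delta\}$$
lies in the $\kappa t$-neighborhood of an affine $(n-2)$-plane. If $\delta$ is small and ${\bf k}$ is large, depending on $\kappa$, then
\begin{equation}\label{notthin}
t\geq r_0\ \text{ and }\ D_t(y)\text{ not thin}\quad\Longrightarrow\quad\Theta(y,t/2)\geq\lambda-\delta_1\,.
\end{equation}
Otherwise rescale to $y=0$, $t=1$ and apply (F2). The limit has $0\in\Sigma$, and there are $n$ affinely independent points $y_l$ with $\Theta(y_l,16\kappa)=\Theta(y_l,16)=\lambda$. By (F1) and analyticity, it is homogeneous about each $y_l$. It is therefore invariant along the hyperplane they span, and $\Sigma$ is this hyperplane. Hence $\Theta(0,1/2)=\lambda$, a contradiction.

If $r<r_0/\kappa$, then $\#F\leq C_\kappa$. Otherwise, let $t_y$ be the largest $t\in\{2^{-j}r\}_{j\geq0}$ with $t\geq r_0/\kappa$ for which $D_t(y)$ is thin. If there is none, let $t_y$ be the smallest number in this range. By \eqref{notthin}, $\Theta(y,t_y)\geq\lambda-\delta_1$ when $t_y<r$. Select disjoint discs $D_{t_i}(y_i)$ among the $D_{t_y}(y)$ so that the $D_{5t_i}(y_i)$ cover $F$. Step 2 at scale $r$ gives $\sum t_i^{n-1}\leq Cr^{n-1}$, with $C$ independent of $\kappa$.

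If $D_{t_i}(y_i)$ is not thin, then $D_{5t_i}(y_i)$ contains at most $C_\kappa$ points of $F$. If it is thin, we cover the points in the definition of thinness by $C\kappa^{2-n}$ discs of radius $\kappa t_i$, and the other points by $C\kappa^{-n}$ such discs. Summing,
$$P(\lambda)\leq C\kappa P(\lambda)+C_\kappa\big(1+P(\lambda-\delta)\big)\,.$$
Choose $\kappa$ with $C\kappa\leq1/2$. Since $P=0$ for $\lambda<0$, finitely many iterations bound $P(C\Lambda)$ independently of $r_0$. This proves the estimate for $r\geq2{\bf k}\eps$, and hence for $r\geq\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmall}(i)]
The Minkowski bound is Proposition \ref{propvol} with $\eps=0$. Thus $\mathcal H^{n-1}$ is locally finite on $\Sigma(u)$, and the $E_j$ have locally finite perimeter \cite[Proposition 3.62]{AFP}. A flat point belongs to the essential boundary of some $E_j$. By (F3) and \cite[Theorem 3.61]{AFP}, $\mathcal H^{n-1}$-almost all of $\Sigma(u)$ lies in the reduced boundaries, which are rectifiable.
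\end{proof}

\subsection{Proof of Theorem \ref{thmAC}}
The $u_k$ are uniformly bounded, and their extensions have locally bounded energy \cite[Section 4]{GM}. So (ii) follows from Proposition \ref{propvol}. We drop the index $k$.

\vskip3pt
\noindent{\it Step 1: Upper bounds.} Let ${\rm d}(x):=\min(\dist(x,S),r_*)$, with $r_*$ small and fixed. We claim that on $\Omega'$,
\begin{equation}\label{ptw}
\dist(u,\cZ)\leq C\eps^\alpha(\eps+{\rm d})^{-\alpha}\,,\qquad|\nabla u|\leq C\eps^\alpha(\eps+{\rm d})^{-1-\alpha}\,.
\end{equation}
Where ${\rm d}\leq\eps$, this follows from interior estimates for bounded solutions at scale $\eps$, see \cite{CS}. Otherwise rescale so that $x=0$ and ${\rm d}(x)=1$. Then $u(D_1)$ lies in the $\varrho$-ball around one well, and the first bound is \cite[Lemma 3.11]{GM}.

For small $h\in\R^n$, set $V:=|v(\cdot+h)-v|/|h|$. By Kato's inequality and the convexity of $W$ near the well, $\dv(z^a\nabla V)\geq0$ in $B^+_{3/4}$ and $z^a\partial_zV\geq c\eps^{-\alpha}V$ on $D_{3/4}$. The even reflection of $V$ is a subsolution, so $V\leq C\Theta(0,1)^{1/2}\leq C$ in $B^+_{1/2}$ by \cite{FKS}. Take a cut-off $\zeta\in C_c^\infty(D_{1/2};[0,1])$ equal to $1$ on $D_{1/4}$. Comparison with $C(1-\zeta)^\e+C'\eps^\alpha$ gives $V\leq C'\eps^\alpha$ on $D_{1/4}$. This proves \eqref{ptw}.

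By (ii) on a slightly larger set, $\int_{\Omega'}(\eps+{\rm d})^{-q}\leq C_q(1+\int_\eps^1r^{-q}\de r)$ for $q>0$. Taking $q=2\alpha$ gives the upper bound in (iii), and $q=1+\alpha$ gives the gradient bound in (i). A bounded set of $BV\cap L^\infty$ is locally precompact in $H^{s'}$ for $s'<1/2$, which proves (i).

\vskip3pt
\noindent{\it Step 2: Lower bounds.} Since $|\nabla W|^2\leq CW$ on bounded sets,
$$\int_{\Omega'}W(u)\geq c\,\eps^{2\alpha}\|(-\Delta)^su\|^2_{L^2(\Omega')}\,.$$
The last norm cannot tend to $0$ along a subsequence, since $u_*$ would then be $s$-harmonic, hence continuous, in $\Omega'$. This settles the case $s<1/4$.

Let $s\geq1/4$. Take a disc $D\Subset\Omega'$ centered on $\Sigma(u_*)$, and $\zeta\in C_c^\infty(\Omega')$ equal to $1$ near $\overline D$. The disc $D$ contains two small discs on which $u$ converges uniformly to two different wells. Let $G:\R^d\to[0,1]$ be Lipschitz, equal to $1$ on the $\varrho$-ball around the first well and to $0$ on the other $\varrho$-balls. For small $h$ in an open cone of directions, a telescoping sum along segments joining the two discs gives $\int_D|G(u(x+h))-G(u(x))|\,\de x\geq c|h|$. The integrand vanishes outside $\mathscr T_{2|h|}(S)$. By (ii) and Cauchy-Schwarz, $\|(\zeta u)(\cdot+h)-\zeta u\|_{L^2}^2\geq c|h|$ for such $h$ with $\eps\leq|h|\leq c$. The commutator of $(-\Delta)^s$ and $\zeta$ maps $L^\infty$ into $L^2$. Therefore
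$$C+\|(-\Delta)^su\|^2_{L^2(\Omega')}\geq c\,[\zeta u]^2_{H^{2s}(\R^n)}\geq c\int_\eps^cr^{-2\alpha}\,\de r\,,$$
and (iii) follows. \qed

\section{Layered partitions}\label{secres}

We now prove Proposition \ref{propres}. Let $U$ be a step function with jumps at $t_1<\dots<t_N$, $N\geq2$, and successive values $\bc_0,\ldots,\bc_N$. Set $\bb_p:=\bc_p-\bc_{p-1}$, and assume that $U(x_n)$ is stationary. A half-space is stationary, and $(-\Delta)^s\chi_{\{x_n>0\}}=c\,{\rm sgn}(x_n)|x_n|^{-\alpha}$. Hence \eqref{forcing}, with $X$ supported near $\{x_n=t_p\}$, gives
\begin{equation}\label{equil}
\sum_{q\neq p}\bb_p\cdot\bb_q\,\frac{{\rm sgn}(t_q-t_p)}{|t_q-t_p|^{\alpha}}=0\qquad(1\leq p\leq N)\,.
\end{equation}
Equivalently,
\begin{equation}\label{equil2}
\int_0^\infty\bb_p\cdot\Big[\big(U(t_p+\tau)-\bc_p\big)+\big(U(t_p-\tau)-\bc_{p-1}\big)\Big]\frac{\de\tau}{\tau^{1+\alpha}}=0\,.
\end{equation}
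Comparing the density on $\{x_n=t_p\}$ with the density at infinity in (F1), we also find $|\bb_p|<|\bc_N-\bc_0|$. The inequality is strict because $U(x_n)$ is not a cone.

\begin{proof}[Proof of Proposition \ref{propres}]
(a) The hypothesis says that all angles formed by three wells are acute. Thus $\bb_1\cdot(\bc-\bc_1)<0$ for every well $\bc\neq\bc_1$, which contradicts \eqref{equil2} for $p=1$. The same argument excludes any $U$ taking only two values.

(b) By (a), we may assume that $U$ takes all three values and that the angle at $\ba_3$ is obtuse, possibly equal to $\pi$. Then $[\ba_1,\ba_2]$ is the longest side, so $U$ never jumps between $\ba_1$ and $\ba_2$. Choose $j\in\{1,2\}$ with $\ba_j\neq\bc_0$, and let $p$ be the first index with $\bc_p=\ba_j$. Then $\bc_{p-1}=\ba_3$. We have $\bb_p\cdot(\bc-\ba_j)<0$ for every well $\bc\neq\ba_j$, and $\bb_p\cdot(\ba_{3-j}-\ba_3)<0$. So the integrand in \eqref{equil2} is nonpositive and not identically zero, a contradiction.

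(c) Fix one of the countably many sequences of indices labeling $\bc_0,\ldots,\bc_N$, and set
$$V(t,\ba):=\sum_{p<q}\bb_p\cdot\bb_q\,(t_q-t_p)^{1-\alpha}\,.$$
Then \eqref{equil} reads $\nabla_tV=0$, and it implies $V=0$ by homogeneity. Where the derivative of $V$ in some scalar coordinate of $\ba$ is nonzero, the equation $V=0$ locally expresses this coordinate as a smooth function of $t$ and of the other coordinates. Solutions of \eqref{equil} then give critical values of this function of $t$. By the theorems of Sard and Fubini, for a.e. $\ba$ every solution of \eqref{equil} also satisfies $\nabla_\ba V=0$.

If $\ba_l\notin\{\bc_0,\bc_N\}$ is a value of $U$, direct differentiation gives
$$\nabla_{\ba_l}V=-\alpha(1-\alpha)\int_{\{U=\ba_l\}}\int_\R\frac{\ba_l-U(t')}{|t-t'|^{1+\alpha}}\,\de t'\de t\,.$$
When this vanishes, $\ba_l$ is a convex combination of the other values of $U$. So only $\bc_0$ and $\bc_N$ can be extreme points of the range of $U$, and all values are collinear. For $d\geq2$ and a.e. $\ba$, no three wells are collinear. Then $U$ takes two values, which was excluded in (a).
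\end{proof}

\section{Identities near a half-space}\label{secflat}

The maps in this section need not be stationary. Fix two distinct wells $\ba_\pm$, and let $\bb:=\ba_--\ba_+$. For $w:\R^{n-1}\to\R$, set $u_w:=\ba_++\bb\,\chi_{\{x_n<w(x')\}}$. In particular $u_0$ is a half-space. We denote its extension by $v_0$ and its density by $\Theta_0$. For a $\cZ$-valued map $u$ and an affine function $\ell$ with $|\nabla\ell|\leq1$, the {\sl height excess} is defined by
$$\ex(u,\ell)^2:=\int_{\R^n}\frac{|x_n-\ell(x')|\,|u-u_\ell|}{(1+|x|)^{n+1+\alpha}}\,\de x\,.$$
A bounded function $\varphi$ on $\R$ satisfies $(\int|\varphi|)^2\leq C\int|t||\varphi|$. Applying this on vertical lines and summing over dyadic balls gives
\begin{equation}\label{tail}
\int_{\R^n}|u-u_\ell|\,(1+|x|)^{-n-\alpha}\,\de x\leq C\ex(u,\ell)\,.
\end{equation}

We call $u$ {\sl tame} in $D_R$ if it is locally constant there outside a closed set $\Sigma$ such that, whenever $x\in\Sigma$ and $D_r(x)\subset D_R$, both \eqref{dens} and
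\begin{equation}\label{mink}
|\mathscr T_t(\Sigma)\cap D_r(x)|\leq Ctr^{n-1}\qquad(0<t\leq r)
\end{equation}
hold. Stationary maps are locally tame by Proposition \ref{propvol}, and tameness is preserved by bi-Lipschitz changes of variables. Note that \eqref{mink} implies $\int_{D_r(x)}\dist(\cdot,\Sigma)^{-\alpha}\leq Cr^{n-\alpha}$.

In the next two lemmas, $R\geq2$ is fixed, $u$ is tame in $D_{3R}$, $\ex:=\ex(u,0)$, $\varphi:=u-u_0$ and $V:=v-v_0$.

\begin{lemma}\label{lemheight}
We have $\int_{B_R^+}z^a\big(|V|^2+\rho^2|\nabla V|^2\big)\leq C\ex^2$.
\end{lemma}

\begin{proof}
By \eqref{tail}, the part of $\varphi$ outside $D_{3R}$ contributes at most $C\ex$ to $|V|$ in $B^+_{2R}$. For $\varphi_1:=\varphi\chi_{D_{3R}}$, Plancherel's theorem gives
$$\int_{\{z<2R\}}z^a|\varphi_1^\e|^2\leq C\int(1+|\xi_n|)^{\alpha-2}|\widehat{\varphi_1}|^2\,\de\xi\leq C\int\Big(\int|\varphi_1|\,\de x_n\Big)^2\de x'\leq C\ex^2\,.$$

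Next, test the equation of $V$ with $\zeta^2\rho^2V$, where $\zeta$ is a cut-off between $B_R$ and $B_{3R/2}$. Since $|(-\Delta)^s\varphi|\leq C(\dist(x,\Sigma)^{-\alpha}+|x_n|^{-\alpha})$, it only remains to bound $\int\zeta^2x_n^2|\varphi|\,\dist(x,\Sigma)^{-\alpha}$. The region where $\dist(x,\Sigma)\geq|x_n|/10$ contributes at most $C\ex^2$. By Vitali's lemma, the rest is covered by the fivefold enlargements of disjoint discs $D=D_{|p_n|/9}(p)$ with $p\in\Sigma$. As $u_0$ is constant on $D$, tameness gives
$$\int_{5D}x_n^2\,\dist(x,\Sigma)^{-\alpha}\leq C|p_n|^{n+2-\alpha}\leq C\int_D|x_n||\varphi|\,.$$
Summing over the discs completes the proof.
\end{proof}

Set $J(\omega):=\int z^a\omega\,(|\nabla v|^2-|\nabla v_0|^2)$. We call a function {\sl axial} if it belongs to $C_c^\infty(B_R)$ and depends only on $(x',\rho)$.

\begin{lemma}\label{lemid}
Let $\omega$ and $h$ be axial, with $(1-\alpha)h+\rho\,\partial_\rho h=\omega$ for $\rho\leq1/2$. Then
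\begin{equation}\label{id1}
I(v,h\by)=J(\omega)+2\int z^ah|\nabla'v|^2-2\int z^a\rho\,\partial_\rho V\cdot(\nabla'h\cdot\nabla')v+O(\ex^2)\,.
\end{equation}
\end{lemma}

\begin{proof}
Inserting $\bX=h\by$ in \eqref{varext} gives
$$I(v,h\by)=\int z^a\Big\{(\omega-\widetilde\omega)|\nabla v|^2+2h|\nabla'v|^2-2\rho\,\partial_\rho h\,|\partial_\rho v|^2-2\rho\,\partial_\rho v\cdot(\nabla'h\cdot\nabla')v\Big\}\,,$$
where $\widetilde\omega:=\omega-(1-\alpha)h-\rho\,\partial_\rho h$ vanishes for $\rho\leq1/2$. We have $\nabla'v_0=0$, $\partial_\rho v_0=0$ and $I(v_0,h\by)=0$. Hence the first term equals $J(\omega)-J(\widetilde\omega)$, and $\partial_\rho v=\partial_\rho V$. Since $|\rho\,\partial_\rho h|\leq C\rho^2$, the third term is $O(\ex^2)$ by Lemma \ref{lemheight}. Finally, $\nabla\widetilde\omega\cdot\nabla v_0=0$, so
$$J(\widetilde\omega)=\int z^a\widetilde\omega|\nabla V|^2+2\int z^a\nabla v_0\cdot\nabla(\widetilde\omega V)=O(\ex^2)+c\int_{\R^n}\widetilde\omega\,\varphi\cdot(-\Delta)^su_0=O(\ex^2)\,.\qedhere$$
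\end{proof}

We now take $R=2$ and $Y\in C_c^\infty(D'_{3/2};\R^{n-1})$. Let $\chi(\rho)$ be a cut-off equal to $1$ on $[0,1/2]$ and supported in $[0,1)$, and set
\begin{equation}\label{defX}
\bX_Y:=\chi\,Y-\frac{\chi\,\dv Y}{1-\alpha}\,\by\,.
\end{equation}
Since $\int z^a|\nabla v_0|^2\chi\,\dv Y=0$, the first term of $I(v,\chi Y)$ is $J(\chi\,\dv Y)$. It cancels with the term $J$ in \eqref{id1}. Writing $T:=\int_{B_2^+}z^a|\nabla'v|^2$, we obtain from Lemma \ref{lemheight} that
\begin{equation}\label{id2}
I(v,\bX_Y)=-2\int z^a\chi\Big\{\sum_{i,j<n}\partial_iY_j\,\partial_iv\cdot\partial_jv+\frac{\dv Y}{1-\alpha}|\nabla'v|^2\Big\}+O\big(\ex^2+\ex\,T^{1/2}\big)\,.
\end{equation}

\section{Lipschitz approximation and excess decay}\label{secdecay}

From now on, we fix a bound $\Lambda$ on the densities, and constants depend only on $n$, $s$, $\cZ$ and $\Lambda$. Using \eqref{dens}, we fix $\eta>0$ with two properties.
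\begin{itemize}[leftmargin=20pt]
\item If $u$ is stationary in $D_{10}$ with densities at most $\Lambda$, and $\ex(u,0)\leq\eta$, then $u=\ba_\pm$ near each point $y$ with $|y|=1$ and $\pm y_n\geq|y'|$.
\item The only two-valued map with interface $\{x_n=0\}$ and $\ex(u,0)\leq\eta$ is $u_0$.
\end{itemize}

\subsection{Flat sequences}

\begin{definition}\label{defconf}
A {\sl configuration} of size $R\geq100$ consists of:
\begin{itemize}[leftmargin=25pt]
\item[(a)] a map $u$, stationary in $D_R$, with $0\in\Sigma(u)$ and $\Theta(x,r)\leq\Lambda$ whenever $D_r(x)\subset D_R$; if $\cZ$ is resonant, we also require $\Theta\geq\Theta_0$ on $\Sigma(u)\cap D_R$;
\item[(b)] disjoint discs $D_{r_i}(x_i)$ with $x_i\in\Sigma(u)\cap D_{22}$, $r_i\leq1$ and $\ex(u_{x_i,r_i},0)=\eta$;
\item[(c)] a $1$-Lipschitz function $w$ with $u=u_w$ a.e. in $D_{10}\setminus\cB$, where $\cB:=\bigcup_iD_{5r_i}(x_i)$.
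\end{itemize}
We set $\m:=\sum_ir_i^{n-\alpha}\delta_{x_i'}$ and $\M:=\m(\R^{n-1})$. A {\sl flat sequence} is a sequence of configurations of sizes $R_k\to\infty$, together with affine functions $\ell_k$, such that $\ex(u_k,\ell_k)+|\nabla\ell_k|\to0$.
\end{definition}

In this section and the next we consider a flat sequence and omit the index $k$. All statements hold for $k$ large. As the constants do not depend on the sequence, we may pass to subsequences in the proofs. We write $\ex:=\ex(u,\ell)$. By \eqref{dens}, $\ell(0)\to0$. So $u\to u_0$ in $L^1_{\rm loc}(\R^n)$, and (F2) applies.

The following lemma is the only place where non-resonance is used.

\begin{lemma}\label{lemtilt}
We have $\sup_ir_i\to0$ and, with $Q_i:=D_{r_i/2}(x_i)\times(r_i,2r_i)$,
\begin{equation}\label{tilt}
\int_{Q_i}z^a|\nabla'v|^2\geq c\,r_i^{n-\alpha}\qquad\forall i\,.
\end{equation}
Consequently, $\M\to0$ and $|\cB|=o(\M)$.
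\end{lemma}

\begin{proof}
The $x_i$ approach $\{x_n=0\}$. So $\ex(u_{x_i,r},0)\to0$, uniformly for $r$ in compact subsets of $(0,1]$, and therefore $\sup r_i\to0$.

Any limit $u_\infty$ of maps $u_{x_i,r_i}$ is stationary in $\R^n$, has densities at most $\Lambda$, and satisfies $0\in\Sigma(u_\infty)$ and $\ex(u_\infty,0)=\eta$. If $\cZ$ is resonant, then $u_\infty$ is also a cone. Indeed, its density at $0$ is at least $\Theta_0$, while $\Theta(x_i,1)\to\Theta_0$. Maps with these properties form a compact family. It thus suffices to show that $\nabla'u_\infty^\e$ cannot vanish on $D_{1/2}\times(1,2)$.

If it did, $u_\infty$ would depend only on $x_n$, by analyticity. It would have finitely many interfaces, by \eqref{mink} in large balls. It would have exactly one, either by non-resonance or because it is a cone. This contradicts $\ex(u_\infty,0)=\eta$ and the choice of $\eta$.

Finally, the $Q_i$ are disjoint and $\nabla'v\to0$ strongly, so $\M\to0$. Also $|\cB|\leq C\M\sup r_i^\alpha$.
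\end{proof}

\begin{lemma}\label{lemcacc}
If $\Theta(0)\geq\Theta_0$, then $\M\leq C_2\,\ex^2$.
\end{lemma}

\begin{proof}
The rotation making the graph of $\ell$ horizontal tends to the identity, and $\int_{Q_i}z^a|\nabla v|^2\leq Cr_i^{n-\alpha}$. So \eqref{tilt} persists, with $c/4$, for the derivatives tangent to this graph. After a rigid motion, we may assume that $\ell=0$ and $\Theta(te_n)\geq\Theta_0$ for some $t\to0$. It then suffices to prove that $\int_{B^+_{30}}z^a|\nabla'v|^2\leq C\ex^2$.

Let $\omega\in C_c^\infty(B_{50})$ be radial, nonincreasing and equal to $1$ on $B_{30}$. Set $\omega_t:=\omega(\cdot-te_n)$. By (F1), $\int z^a\omega_t|\nabla v|^2\geq\int z^a\omega|\nabla v_0|^2$. Now apply (F1) to $v_0$ at the center $te_n$, between a given radius and infinity. Since $(\bx-te_n)\cdot\nabla v_0=-t\partial_nv_0$, we get
$$\int z^a\omega_t|\nabla v_0|^2\leq\int z^a\omega|\nabla v_0|^2-ct^2\,.$$
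Thus $J(\omega_t)\geq ct^2$. We have $|\omega_t-\omega|\leq C(|t|\rho+t^2)$. Lemma \ref{lemheight} and the strong convergence $v\to v_0$ then give $|J(\omega_t)-J(\omega)|\leq C|t|\ex+o(t^2)$. Hence $J(\omega)\geq-C\ex^2$.

Apply Lemma \ref{lemid} with $R=100$ and $h:=\chi_1(\rho)\int_0^1\omega(x',\tau\by)\tau^{-\alpha}\de\tau$, where $\chi_1$ is a cut-off between $[0,30]$ and $[0,50]$. The function $h$ is smooth and nonnegative, so $|\nabla h|^2\leq Ch$. Since $I(v,h\by)=0$, \eqref{id1} yields
$$\int z^ah|\nabla'v|^2\leq C\ex^2+C\ex\Big(\int z^ah|\nabla'v|^2\Big)^{1/2}.$$
As $h\geq1$ on $B_{30}^+$, the lemma follows.
\end{proof}

\subsection{The equation of the approximating graph}
For functions on $\R^{n-1}$ we write
$$\D w:=\frac{w(x')-w(y')}{|x'-y'|}\,,\qquad\de\nu:=\frac{\de x'\de y'}{|x'-y'|^{n-2+\alpha}}\,,\qquad[w]^2:=\int|\D w|^2\de\nu\,.$$
Thus $[\,\cdot\,]$ is the seminorm of $H^\sigma(\R^{n-1})$ with $\sigma:=(1+\alpha)/2$. Let $\cG''(t)=(1+t^2)^{-(n+\alpha)/2}$ and $\cG(0)=\cG'(0)=0$. Integrating along pairs of vertical lines, as in \cite{CL}, shows that under compactly supported Lipschitz perturbations of $w$ the energy of $u_w$ varies like
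$$\cA(w):=c_*\int\cG(\D w)\,\de\nu\,,\qquad c_*:=\gamma_{n,s}|\bb|^2/2\,.$$
Only differences of $\cA$ will be used, and these converge absolutely. We set $\langle\rH(w),\varphi\rangle:=c_*\int\cG'(\D w)\D\varphi\,\de\nu$. This is the weak nonlocal mean curvature operator, and it vanishes on affine functions. For Lipschitz $w_1$ and $w_2$,
\begin{equation}\label{lin}
\langle\rH(w_1)-\rH(w_2),\varphi\rangle=c_*\int\kappa\,\D(w_1-w_2)\,\D\varphi\,\de\nu\,,\qquad c\leq\kappa\leq1\,,
\end{equation}
where $c$ depends on the Lipschitz constants. Moreover $\kappa\to1$ pointwise if $w_1,w_2\to0$ pointwise. For a cut-off $\zeta$ and $\psi:=w_1-w_2\in L^2$, the identity $\D\psi\,\D(\zeta^2\psi)=|\D(\zeta\psi)|^2-\psi(x')\psi(y')|\D\zeta|^2$ gives
\begin{equation}\label{cacc}
c\,[\zeta\psi]^2\leq\langle\rH(w_1)-\rH(w_2),\zeta^2\psi\rangle+C_\zeta\|\psi\|^2_{L^2}\,.
\end{equation}

We use the following result of Fall \cite[Theorem 1.5]{Fall}.
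\begin{enumerate}[leftmargin=28pt]
\item[(F4)] If $w$ is Lipschitz and $\rH(w)=f$ in $D'_2$ with $f$ Lipschitz, then $w\in C^{2,\beta}(D'_1)$ for $\beta<\alpha$, with a bound depending only on the $C^{0,1}(D'_2)$-norms of $w$ and $f$. If $f\in C^{j,\beta}$ with $j\geq1$, then $w\in C^{j+1+\alpha+\beta}$ locally, whenever the exponent is not an integer.
\end{enumerate}

Returning to the flat sequence, set $\lambda^2:=\ex^2+\M$. Since $|\cB|\to0$, we have $w\to0$ uniformly on $D'_9$, and $\|w-\ell\|^2_{L^2(D'_9)}\leq C(\ex^2+|\cB|)\leq C\lambda^2$. We replace $w$ by $\ell+\zeta(w-\ell)$, where $\zeta$ is a cut-off between $D'_8$ and $D'_9$. The new $w$ is $2$-Lipschitz. Define
$$u^\sharp:=u\,\chi_{D_8}+u_w\,\chi_{D_8^c}\,,\qquad\phi:=u^\sharp-u_w\,,\qquad g:=(-\Delta)^s(u-u^\sharp)\,,$$
and $f(x'):=-\bb\cdot g(x',w(x'))$. Then $\phi$ vanishes outside $\cB$, and $g$ is smooth in $D_8$. By \eqref{tail}, $\|g\|_{C^2(D_7)}+\|f\|_{C^{0,1}(D'_6)}\leq C\lambda$. For $X\in C^1_c(D_7;\R^n)$, stationarity and \eqref{forcing} give
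\begin{equation}\label{eqsharp}
\delta\cE(u^\sharp)[X]=\int f\,(X_n-X'\cdot\nabla w)(x',w(x'))\,\de x'+O\big(\|X\|_{C^1}|\cB|\big)\,.
\end{equation}
Both $u^\sharp$ and $u_w$ are locally constant outside the union of $\Sigma(u)\cap D_8$, $\partial D_8$ and the graph of $w$. This union satisfies \eqref{mink}, whence
\begin{equation}\label{badball}
\int_{D_{5r_i}(x_i)}\int_{\R^n}\big(|u^\sharp(x)-u^\sharp(y)|^2+|u_w(x)-u_w(y)|^2\big)K(x-y)\,\de y\de x\leq Cr_i^{n-\alpha}\,.
\end{equation}

\begin{lemma}\label{lemeqw}
Let $O\subset\R^{n-1}$ be open. For Lipschitz $\varphi$ supported in a fixed compact subset of $O\cap D'_6$,
\begin{equation}\label{eqw}
|\langle\rH(w)-f,\varphi\rangle|\leq C\|\varphi\|_{C^{0,1}}\big(\m(O)+o(\M)\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
By approximation we may take $\varphi$ smooth. Apply \eqref{eqsharp} to $X:=\varphi(x')\chi(|x_n|)e_n$, for which $\delta\cE(u_w)[X]=\langle\rH(w),\varphi\rangle$. By \eqref{varker}, the difference $\delta\cE(u^\sharp)[X]-\delta\cE(u_w)[X]$ involves only pairs with a point in $\cB$, and $|k_X|\leq C\|\varphi\|_{C^{0,1}}K$. The discs with $x_i'\in O$ are handled by \eqref{badball}. The others stay at a fixed distance from ${\rm spt}\,X$, and contribute $O(\|\varphi\|_{C^{0,1}}|\cB|)$.
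\end{proof}

\begin{lemma}\label{lemdecay}
For each fixed $\theta\in(0,1/10]$, there are affine functions $\ell'$ such that
$$|\nabla\ell'-\nabla\ell|\leq C\lambda\,,\qquad\ex(u_{0,\theta},\ell')^2\leq C_1\theta^\alpha\lambda^2\,,$$
with $C$ and $C_1$ independent of $\theta$.
\end{lemma}

\begin{proof}
We may assume $\lambda>0$. The functions $(w-\ell)/\lambda$ are supported in $\overline{D'_9}$ and bounded in $L^2$. By \eqref{cacc} and \eqref{eqw}, they are bounded in $H^\sigma(D'_5)$. They converge to some $\omega$, weakly in these spaces and strongly in $L^2(D'_5)$. As $\M/\lambda\to0$, \eqref{lin} and \eqref{eqw} show that $(-\Delta)^\sigma\omega$ is a multiple of the Lipschitz function $\lim f/\lambda$ in $D'_4$. Since $2\sigma>1$, linear estimates give $\|\omega\|_{C^2(D'_1)}\leq C$.

Let $\hat\ell:=\ell+\lambda(\omega(0)+\nabla\omega(0)\cdot x')$ and $\ell':=\hat\ell(\theta\,\cdot)/\theta$. Then
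$$\ex(u_{0,\theta},\ell')^2=\theta^\alpha\int|x_n-\hat\ell|\,|u-u_{\hat\ell}|\,(\theta+|x|)^{-n-1-\alpha}\,\de x\,.$$
Distinguishing whether $|x_n-\ell|>2|\ell-\hat\ell|$ or not, we bound the integral over $D_1^c$ by
$$C\ex^2+C\int|\ell-\hat\ell|^2(1+|x'|)^{-n-1-\alpha}\,\de x'\leq C\lambda^2\,.$$
The integral over $D_1$ is at most
$$C\int_{D'_1}\frac{|w-\hat\ell|^2}{(\theta+|x'|)^{n+1+\alpha}}\,\de x'+C_\theta|\cB|\leq C\lambda^2\int_{D'_1}|x'|^{3-n-\alpha}\,\de x'+o(\lambda^2)\leq C\lambda^2\,.\qedhere$$
\end{proof}

\section{A Harnack inequality for the defect measure}\label{secharn}

The measure $\m$ may be far smaller than the excess, and then the blow-up of Lemma \ref{lemdecay} does not detect it. The point of the next proposition is that its error is small compared with $\M$ itself.

\begin{proposition}\label{propharn}
There is a constant $C_0$ such that, along every flat sequence and for each fixed $\tau\in(0,1)$,
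$$\m(D'_1)\leq C_0\,\tau^{\alpha-n}\,\m(D'_\tau)+o(\M)\,.$$
\end{proposition}

\begin{proof}
We may assume that $\ell=0$ and $\M>0$.

\vskip3pt
\noindent{\it Step 1: A smooth comparison graph.} Let $\vartheta:=\dist(\cdot,\R^{n-1}\setminus D'_5)$, and let $\mathcal K$ be the compact convex set of $5$-Lipschitz functions $\omega$ with $|\omega-w|\leq\vartheta$. Let $\bar w$ minimize $\cA(\omega)-\cA(w)-\int f(\omega-w)$ over $\mathcal K$. Then
\begin{equation}\label{vi}
\langle\rH(\bar w)-f,\omega-\bar w\rangle\geq0\qquad\forall\omega\in\mathcal K\,.
\end{equation}

We first show that $\bar w$ is $4$-Lipschitz, by the Hilbert-Haar sliding argument. For $h\neq0$, set $w_1:=\bar w(\cdot+h)-4|h|$ and $\varphi:=(w_1-\bar w)_+$. Since $w\pm\vartheta$ are $3$-Lipschitz, both $\bar w+\varphi$ and $\bar w-\varphi(\cdot-h)$ belong to $\mathcal K$. So \eqref{vi} gives
$$\langle\rH(w_1)-\rH(\bar w),\varphi\rangle\leq\int\big(f(\cdot+h)-f\big)\varphi\leq C\lambda|h|\int\varphi\,.$$
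On the other hand, $w_1-\bar w\leq-|h|$ outside $D'_5$. The integrand in \eqref{lin} is nonnegative, and the pairs with one point outside $D'_5$ bound the left side from below by $c|h|\int\varphi$. As $\lambda\to0$, we get $\varphi=0$.

Set $\psi:=w-\bar w$, which vanishes outside $D'_5$. By \eqref{lin}, \eqref{vi} with $\omega=w$, and \eqref{eqw},
\begin{equation}\label{psi1}
c\,[\psi]^2\leq\langle\rH(w)-f,\psi\rangle\leq C\M\,.
\end{equation}
In particular $\psi\to0$ uniformly. So the constraints are eventually inactive on each compact subset of $D'_5$, and $\rH(\bar w)=f$ there. By (F4) and interpolation,
\begin{equation}\label{wbar}
\|\bar w\|_{L^\infty(\R^{n-1})}+\|\bar w\|_{C^2(D'_3)}\to0\,.
\end{equation}
For $\varphi\in C_c^\infty(D'_5)$ we have $\langle\rH(w)-\rH(\bar w),\varphi\rangle=O(\M)$. Hence any weak limit of $\psi/\sqrt\M$ in $H^\sigma$ is $\sigma$-harmonic in $D'_5$ and vanishes outside, so it is zero. By the compact embedding into $L^2$,
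\begin{equation}\label{psi2}
\|\psi\|^2_{L^2}=o(\M)\,.
\end{equation}

We flatten the graph of $\bar w$ by the volume preserving bi-Lipschitz map $\Phi(x):=(x',x_n+\bar w(x'))$. Set
$$\widetilde u:=u^\sharp\circ\Phi=u_\psi+\widetilde\phi\,,\qquad\widetilde\phi:=\phi\circ\Phi\,,\qquad\widetilde v:=\widetilde u^{\,\e}\,.$$
Then $\widetilde u$ is tame in $D_6$, and
\begin{equation}\label{etilde}
\ex(\widetilde u,0)^2\leq C\big(\|\psi\|^2_{L^2}+|\cB|\big)=o(\M)\,.
\end{equation}

\noindent{\it Step 2: The flattened map is almost stationary.} Fix $Y$, and let $\widetilde X$ be the trace on $\R^n$ of the field $\bX_Y$ in \eqref{defX}. We claim that
\begin{equation}\label{almost}
\delta\cE(\widetilde u)[\widetilde X]=o(\M)\,.
\end{equation}
Let $X:=\Phi_*\widetilde X$, which is bounded in $C^1_c(D_7)$. We have $X\circ\Phi=\widetilde X+(\widetilde X'\cdot\nabla\bar w)e_n$ and $(\dv X)\circ\Phi=\dv\widetilde X$. So \eqref{wbar} gives
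$$|k_X(\Phi(x),\Phi(y))-k_{\widetilde X}(x,y)|\leq o(1)\,K(x-y)\,.$$
By \eqref{varker} and \eqref{badball}, it follows that
\begin{equation}\label{swap}
\delta\cE(u^\sharp)[X]-\delta\cE(\widetilde u)[\widetilde X]=\delta\cE(u_w)[X]-\delta\cE(u_\psi)[\widetilde X]+o(\M)\,.
\end{equation}

The flow of $\widetilde X$ maps the graph of $\psi$ to that of $\psi_t$, where $\psi_t\circ\beta_t=e_t\psi$. Here $\beta_t$ is the flow of $Y$, and $e_t$ is smooth and equal to $1$ outside ${\rm spt}\,Y$. The flow of $X$ maps the graph of $w$ to that of $\bar w+\psi_t$. Up to a constant independent of $t$,
$$\cA(\bar w+\psi_t)-\cA(\psi_t)=\langle\rH(\bar w),\psi_t\rangle+c_*\int R(\D\bar w,\D\psi_t)\,\de\nu\,,$$
where
$$R(p,q):=\int_0^q(q-r)\big(\cG''(p+r)-\cG''(r)\big)\,\de r\,.$$
Since $\rH(\bar w)=f$ in $D'_3$, the derivative at $t=0$ of the first term is the integral in \eqref{eqsharp}.

In the second term, change variables by $\beta_t$ before differentiating. Only pairs with a point in ${\rm spt}\,Y$ move. For these, the first argument of $R$ and its $t$-derivative are $o(1)$ by \eqref{wbar}. The second argument and its $t$-derivative are bounded by $C|\D\psi|+C|\psi(y')|\min(1,|x'-y'|^{-1})$. Moreover,
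$$|R|\leq C|p|q^2\,,\qquad|\partial_pR|\leq Cq^2\,,\qquad|\partial_qR|\leq C|pq|\,.$$
So the derivative of the second term is $o(1)([\psi]^2+\|\psi\|_{L^2}^2)=o(\M)$. Together with \eqref{eqsharp} and \eqref{swap}, this proves \eqref{almost}.

\vskip3pt
\noindent{\it Step 3: The tilt of $\widetilde v$ is comparable to $\m$.} For every compactly supported Lipschitz function $\omega$,
\begin{equation}\label{graphtilt}
\int_{\R^{n+1}_+}z^a|\nabla'u_\omega^\e|^2\leq C[\omega]^2\,.
\end{equation}
Indeed, the left side is $c\int|\xi'|^2|\xi|^{\alpha-2}|\widehat{u_\omega-u_0}|^2\de\xi$, and
$$|\xi'|^2|\xi|^{\alpha-2}\leq C\int_{\{|h|<1/|\xi_n|\}}\big(1-\cos(h\cdot\xi')\big)|h|^{1-n-\alpha}\,\de h\,.$$
The Fourier transform of $u_\omega-u_0$ in $x_n$ is $\bb\int_0^{\omega(x')}e^{-it\xi_n}\de t$, whose increments in $x'$ are bounded by $|\bb|$ times those of $\omega$. Plancherel's theorem in $x'$ and integration in $\xi_n$ give \eqref{graphtilt}.

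By \eqref{badball}, $[\widetilde\phi]^2_{H^s(\R^n)}\leq C\M$. With \eqref{psi1} and \eqref{graphtilt}, this yields
\begin{equation}\label{Tglob}
\int_{\R^{n+1}_+}z^a|\nabla'\widetilde v|^2\leq C\M\,.
\end{equation}

To localize this bound, let $\zeta(x')$ be a cut-off between $D'_{\tau/4}$ and $D'_{\tau/2}$. The norm $\|\zeta^2\psi\|_{C^{0,1}}$ is eventually bounded independently of $\tau$, because $\psi\to0$ uniformly. So \eqref{cacc}, \eqref{eqw} and \eqref{psi2} give $[\zeta\psi]^2\leq C\m(D'_\tau)+o(\M)$. By \eqref{badball}, the same bound holds for $[\zeta\widetilde\phi]^2_{H^s}$. The remainder $\widetilde u-u_{\zeta\psi}-\zeta\widetilde\phi$ vanishes on $D'_{\tau/4}\times\R$, and its $L^1$-norm is $o(\sqrt\M)$. The gradient of its extension is thus $o(\sqrt\M)z^{\alpha-1}$ in $B^+_{\tau/8}$. Hence
\begin{equation}\label{Tloc}
\int_{B^+_{\tau/8}}z^a|\nabla'\widetilde v|^2\leq C\m(D'_\tau)+o(\M)\,,
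\end{equation}
with $C$ independent of $\tau$.

Conversely, let $x_i'\in D'_1$ and $\widetilde x_i:=\Phi^{-1}(x_i)$. By \eqref{wbar} and \eqref{mink}, $\widetilde u_{\widetilde x_i,r_i}-u_{x_i,r_i}\to0$ in $L^1_{\rm loc}(\R^n)$, uniformly in $i$. So \eqref{tilt} holds for $\widetilde v$, with $c/2$, on the disjoint sets $D_{r_i/2}(\widetilde x_i)\times(r_i,2r_i)$. These sets shrink to $\overline{D'_1}\times\{\by=0\}$.

\vskip3pt
\noindent{\it Step 4: The limiting stress.} By \eqref{Tglob}, the measures $\M^{-1}z^a\,\partial_i\widetilde v\cdot\partial_j\widetilde v\,\de\bx$, for $i,j<n$, converge weakly* on $B_2$ to a nonnegative matrix valued measure $(\mu_{ij})$. By \eqref{etilde} and Lemma \ref{lemheight}, it is supported on $\{\by=0\}$. Let $\mu$ be its trace. Step 3 gives
\begin{equation}\label{compar}
\limsup\frac{\m(D'_1)}\M\leq C\mu(D'_{5/4})\,,\qquad\mu(D'_{\tau/8})\leq C\liminf\frac{\m(D'_\tau)}\M\,.
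\end{equation}
Apply \eqref{id2} to $\widetilde v$ and divide by $\M$. By \eqref{etilde}, \eqref{almost} and \eqref{Tglob}, the limit is
$$(1-\alpha)\sum_{i,j<n}\int\partial_iY_j\,\de\mu_{ij}+\int\dv Y\,\de\mu=0\qquad\forall Y\in C^\infty_c(D'_{3/2};\R^{n-1})\,.$$
Take $Y=\zeta(|x'|/r)\,x'$, where $\zeta\geq0$ is nonincreasing, constant near $0$ and supported in $[0,1]$. Since $(\mu_{ij})\geq0$, we obtain
$$(n-\alpha)\int\zeta(|x'|/r)\,\de\mu\geq r\frac{\de}{\de r}\int\zeta(|x'|/r)\,\de\mu\,.$$
Hence $r\mapsto r^{\alpha-n}\mu(D'_r)$ is nonincreasing on $(0,3/2)$. So $\mu(D'_{5/4})\leq(10/\tau)^{n-\alpha}\mu(D'_{\tau/8})$, and \eqref{compar} completes the proof.
\end{proof}

\section{Regularity of stationary partitions}\label{secproof}

Both regularity theorems follow from one statement.

\begin{proposition}\label{propmain}
Let $x_0$ be a flat point of a stationary map $u$. Assume that $\cZ$ is non-resonant, or that $\Theta\geq\Theta(x_0)$ on $\Sigma(u)$ near $x_0$. Then $x_0$ is regular.
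\end{proposition}

\begin{proof}
We may assume that $x_0=0$ and that $u_0$ is a blow-up of $u$ at $0$, so that $\Theta(0)=\Theta_0$. Let $\Lambda$ bound the densities near $0$. Fix $\theta\leq1/10$ with $C_1(1+C_2)\theta^\alpha\leq\theta^{\alpha/2}$. By contradiction, there is $\delta_0>0$ such that every configuration with $\ex(u,\ell)+|\nabla\ell|+1/R\leq\delta_0$ satisfies $\sup r_i\leq\theta$ and the conclusions of Lemmas \ref{lemcacc} and \ref{lemdecay}. After rescaling, $u$ satisfies (a) in Definition \ref{defconf}, with $1/R$ and $\ex(u,0)$ as small as we wish.

\vskip3pt
\noindent{\it Step 1: Construction of the graph.} Let $Z:=D'_{30}\times(-30,30)$. For $x\in\Sigma(u)\cap Z$, set
$$r(x):=\sup\{r\leq100:\ex(u_{x,r},0)\geq\eta\}\,,$$
with $r(x):=0$ if this set is empty. By (F2), we may assume that $r(x)\leq1/2$ and that $u=\ba_\pm$ in $Z\cap\{\pm x_n\geq1\}$. By the choice of $\eta$,
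\begin{equation}\label{cone}
u=\ba_\pm\text{ near each }y\in Z\text{ with }|y-x|>r(x)\text{ and }\pm(y_n-x_n)\geq|y'-x'|\,.
\end{equation}
Define the $1$-Lipschitz function
$$w(y'):=\inf\big\{x_n+r(x)+|y'-x'|:x\in\Sigma(u)\cap Z\big\}\,.$$
By \eqref{cone}, $u=\ba_+$ above its graph in $Z$. Suppose that $y\in Z$ lies below the graph and that $u$ is not equal to $\ba_-$ near $y$. Then there is $x\in\Sigma(u)\cap Z$ with $x'=y'$ and $x_n\leq y_n$. So $y_n<w(y')\leq x_n+r(x)$, that is, $y\in D_{r(x)}(x)$.

Among the discs $D_{r(x)}(x)$ with $r(x)>0$, select disjoint ones $D_{r_i}(x_i)$ whose fivefold enlargements cover all of them. Then $u=u_w$ a.e. in $Z\setminus\bigcup D_{5r_i}(x_i)$, and $\ex(u_{x_i,r_i},0)=\eta$ by continuity. From now on $w$ and $\m:=\sum r_i^{n-\alpha}\delta_{x'_i}$ are fixed, and we set $F(t):=\m(D'_t)$.

For $x\in\Sigma(u)\cap D_1$ and $r\leq1$, consider the discs with $|x_i'-x'|<10r+5r_i$. We call $(x,r)$ {\sl admissible} if all of them have $r_i\leq r$. Their centers then lie in $D_{22r}(x)$, by \eqref{cone}. After rescaling, they form a configuration together with $u_{x,r}$ and the rescaled graph. We denote its total mass by $\M(x,r)$. If moreover $\ex(u_{x,r},\ell)+|\nabla\ell|\leq\delta_0/2$, then $(x,\theta r)$ is admissible,
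\begin{equation}\label{mass}
\m(D'_r(x'))\leq r^{n-\alpha}\M(x,r)\leq\m(D'_{11r}(x'))\,,
\end{equation}
and there is an affine function $\ell'$ such that, with $\lambda^2:=\ex(u_{x,r},\ell)^2+\M(x,r)$,
\begin{equation}\label{step}
\ex(u_{x,\theta r},\ell')^2\leq C_1\theta^\alpha\lambda^2\,,\qquad|\nabla\ell'-\nabla\ell|\leq C\lambda\,.
\end{equation}

\noindent{\it Step 2: Decay at the flat point.} The pair $(0,1)$ is admissible, and Lemma \ref{lemcacc} applies at the origin. By induction, \eqref{step} produces affine functions $\ell_j$, starting from $\ell_0=0$, such that
$$\ex(u_{0,\theta^j},\ell_j)^2\leq\theta^{j\alpha/2}\ex(u,0)^2\,,\qquad|\nabla\ell_{j+1}-\nabla\ell_j|\leq C\theta^{j\alpha/4}\ex(u,0)\,.$$
The smallness condition is preserved, because the increments are summable. Thus the blow-up at $0$ is unique, and it must be $u_0$. By Lemma \ref{lemtilt}, the discs with $|x_i'|<10r+5r_i$ have radius $o(r)$ as $r\to0$. By Lemma \ref{lemcacc} and \eqref{mass}, $F(t)\leq Ct^{n-\alpha+\alpha/2}$ for $t\leq1$. In particular,
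\begin{equation}\label{Fdecay}
F(t)=o(t^\beta)\,,\qquad\beta:=n-\alpha+\alpha/4\,.
\end{equation}

\noindent{\it Step 3: The measure $\m$ vanishes near $0$.} Suppose that $F(t)>0$ for all $t>0$. The function $G:=F^{1/\beta}$ is nondecreasing, and $G(t)=o(t)$. By the weak type inequality for the maximal function of the measure $\de G$, there is a sequence $T\to0$ such that
\begin{equation}\label{maxi}
G(T+r)-G(T-r)\leq r\qquad\forall r\in(0,T]\,.
\end{equation}
Fix a large $N$, to be chosen independently of $T$. Pick $t\in(0,T)$ at which $F(t)t^{-\beta}(T-t)^N$ is at least half of its supremum. Then
\begin{equation}\label{select}
F(t')\leq2F(t)\Big(\frac{t'}t\Big)^\beta\Big(\frac{T-t}{T-t'}\Big)^N\qquad\forall t'\in(0,T)\,.
\end{equation}
Along a subsequence, one of the following two cases occurs.

\vskip3pt
\noindent{\it Case 1: $t\leq T/22$.} The configurations at $(0,t)$ form a flat sequence. Proposition \ref{propharn}, \eqref{mass} and \eqref{select} give
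$$F(t)\leq C_0\tau^{\alpha-n}F(\tau t)+o(1)F(11t)\leq\big(2C_0\tau^{\alpha/4}+o(1)\big)F(t)\,.$$
This is impossible for $\tau$ small.

\vskip3pt
\noindent{\it Case 2: $t>T/22$.} Let $h:=(T-t)/22<t$. By \eqref{select},
\begin{equation}\label{backfor}
F(t-h/4)\leq2(88/89)^NF(t)\,,\qquad F(t+11h)\leq C_NF(t)\,.
\end{equation}
For $N$ large, the first inequality gives $G(t)\leq2(G(t)-G(t-h/4))$. So \eqref{maxi} yields first $G(t)\leq Ch$, and then
\begin{equation}\label{growth}
F(T+11r)\leq Cr^\beta\qquad\text{for }h\leq r\leq T/11\,.
\end{equation}

Let $\{p'_l\}$ be a maximal $h/4$-separated subset of the sphere $\{|x'|=t-h/2\}$. Since $u_{0,T}\to u_0$, there are points $p_l\in\Sigma(u)$ above the $p_l'$ at height $o(T)$. We claim that the configurations at $(p_l,h)$ form a flat sequence, for any choice of $l$.

To see this, let $\rho_j:=\theta^{j-J}h$ for $0\leq j\leq J$, with $J$ chosen so that $\rho_0\in(\theta T/11,T/11]$. By Step 2, $(p_l,\rho_0)$ is admissible and $\ex(u_{p_l,\rho_0},0)\to0$ uniformly in $l$. As long as \eqref{step} can be iterated, \eqref{mass} and \eqref{growth} give $\M(p_l,\rho_j)\leq C\rho_j^{\alpha/4}$. Since $C_1\theta^\alpha<1$, the successive values of $\lambda$ have sum at most
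$$C\big(\ex(u_{p_l,\rho_0},0)+T^{\alpha/8}\big)=o(1)\,.$$
So the excess and the slope remain $o(1)$, the iteration reaches $\rho_J=h$, and the claim follows.

Proposition \ref{propharn} with $\tau=1/8$ now gives, uniformly in $l$,
$$\m(D'_h(p'_l))\leq8^nC_0\,\m(D'_{h/8}(p'_l))+o(1)\,\m(D'_{11h}(p'_l))\,.$$
The discs on the left cover $D'_t\setminus D'_{t-h/4}$. The discs $D'_{h/8}(p'_l)$ are disjoint and contained in $D'_{t-h/4}$. The discs $D'_{11h}(p_l')$ have bounded overlap and lie in $D'_{t+11h}$. Summing over $l$ and using \eqref{backfor},
$$F(t)\leq\big(2(1+8^nC_0)(88/89)^N+o(1)\big)F(t)\,.$$
This is impossible if $N$ was chosen large enough.

\vskip3pt
\noindent{\it Step 4: Conclusion.} We have shown that $F(t)=0$ for some $t>0$. By \eqref{mass}, the configuration at $(0,r)$ has no discs when $r$ is small. So, after rescaling, $u=u_w$ near $0$. By Lemma \ref{lemeqw}, $\rH(w)=-\bb\cdot g(x',w(x'))$ near $0$, with $g$ smooth. Applying (F4) repeatedly shows that $w$ is $C^\infty$ near $0$.
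\end{proof}

\begin{proof}[Proof of Theorem \ref{thmreg}]
Combine Proposition \ref{propmain} with (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmall}(ii)]
The regular set is open by definition. If an open set $O\subset\Omega$ meets $\Sigma(u)$, then $\mathcal H^{n-1}(\Sigma(u)\cap O)>0$ by \eqref{dens} and the relative isoperimetric inequality. So flat points are dense in $\Sigma(u)$, by (F3). Their densities take finitely many values. Let $x_0$ have the least density among the flat points in $O$. By upper semicontinuity, $\Theta\geq\Theta(x_0)$ on all of $\Sigma(u)\cap O$. Proposition \ref{propmain} shows that $x_0$ is regular.
\end{proof}

\end{document}
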